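\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\weakto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Absence of dispersion for the half-wave equation]{Absence of dispersion and soliton formation for the $L^2$-critical half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the focusing half-wave equation
$$i\partial_t u = Du-|u|^2u$$
on the line. We prove that no nonzero global solution with localized data disperses, whatever its mass.

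When the mass is small, every such solution forms a soliton-like wave. Its $L^4$ norm is bounded below for all times, and along a sequence of times it resolves into a nonempty family of compact solutions, each strictly slower than light. No symmetry, sign condition or genericity is assumed. We also show that the minimal mass blowup solutions of Krieger, Lenzmann and Rapha\"el cannot disperse in the past. The proofs rest on a monotonicity formula for the energy measured in a frame that moves at the speed of light.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Setting of the problem}

This paper concerns the focusing half-wave equation
\begin{equation}\label{HW}
i\partial_t u=Du-|u|^2u,\qquad u:I\times\R\to\C,\qquad \widehat{Dg}(\xi)=|\xi|\hat g(\xi).
\end{equation}
Solutions are continuous in time with values in $H^{1/2}(\R)$; Appendix \ref{app:cauchy} recalls the Cauchy theory. The flow preserves the mass, the momentum and the energy,
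$$
M=\int|u|^2,\qquad P=\int\bar u\,(-i\partial_xu),\qquad E=\frac12\int|D^{\frac12}u|^2-\frac14\int|u|^4 .
$$
The scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$ leaves $M$ unchanged. If $u$ is a solution, so are $u(t,-x)$ and $\bar u(-t,x)$. Solutions with $M<M(Q)$ are global and bounded in $H^{1/2}$, where $Q>0$ is the ground state of $DQ+Q=Q^3$ (see \cite{FL}).

Krieger, Lenzmann and Rapha\"el \cite{KLR} constructed two families of solutions that do not disperse: traveling waves $e^{it}Q_v(x-vt)$, whose mass tends to $0$ as $|v|\to1$, and blowup solutions of minimal mass $M(Q)$. They raised three questions. The first is the uniqueness of the minimal elements. The second is their behavior in the past, where they were expected to scatter. The third is to understand the flow below the ground state mass, given that arbitrarily small solitary waves are present. We address the second and the third.

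The later work known to us deals with particular solutions or particular regimes. Traveling waves and the resulting failure of small data scattering are studied in \cite{BGLV}. G\'erard, Lenzmann, Pocovnicu and Rapha\"el \cite{GLPR} built a two-soliton with a transient turbulent regime. Chen \cite{Ch} obtained dense sets of data with growing Sobolev norms by gluing distant wave packets. Blowup slightly above the threshold is analyzed in \cite{KKP1,KKP2,Pa}. These results leave open whether a given small bump, for instance a real Gaussian, eventually spreads out and decays.

\subsection{The NLS and Szeg\H o problems}

For the classical focusing equations, small localized data decay. All solutions of the mass critical NLS below the ground state scatter \cite{Do}. Small localized solutions of the cubic NLS on the line decay like $t^{-1/2}$ \cite{HN}. For KdV, solitons emerge precisely when the Lax operator has eigenvalues \cite{ES}, and many localized data produce none.

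The cubic Szeg\H o equation behaves differently. Pocovnicu \cite{Po1} proved that its strongly generic rational solutions split into solitons, and G\'erard and Grellier \cite{GG} recently established a resolution into solitons and breathers. Both works use complete integrability. The Szeg\H o flow approximates small solutions of the half-wave equation, but the approximation is known only on finite time intervals \cite{Po2}. It does not control the exchange between left and right moving waves as $t\to\infty$.

\subsection{Statement of the main results}

Fix a smooth function $\chi$ with $0\leq\chi\leq1$, $\chi(x)=0$ for $|x|\leq1$ and $\chi(x)=1$ for $|x|\geq2$. Put $\chi_R=\chi(\cdot/R)$. We call $g\in H^{1/2}$ \emph{localized} if
\begin{equation}\label{loc}
\lim_{R\to\infty}R\,\|D^{\frac12}(\chi_Rg)\|_{2}^2=0 .
\end{equation}
This class is invariant under scaling. It contains every compactly supported $g\in H^{1/2}$, and every $g\in H^1$ with $xg\in L^2$.

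A \emph{localized solution} is a solution of \eqref{HW} on $(0,\infty)$ such that, for some $R_0$, the function $\chi_{R_0}u(t)$ converges in $H^{1/2}$ as $t\to0^+$ to a localized function. Every forward global solution with localized data is of this kind. The definition also allows a singularity at $t=0$.

Let $g_\pm=\Pi_\pm g$ be the parts of $g$ with positive and negative frequencies. We measure concentration by the scale invariant norm
\begin{equation}\label{star}
\|g\|_*=\max_\pm\ \sup_{s>0}\ s^{\frac12}\|e^{-sD}g_\pm\|_{\infty}\ \leq\ (4\pi)^{-\frac12}\|g\|_{2}.
\end{equation}
It is equivalent to the norm of $\dot B^{-1/2}_{\infty,\infty}$. Up to the factor $(4\pi)^{-1/2}$, it is the largest correlation of $g$ with an $L^2$ normalized translate and dilate of $(x\pm i)^{-1}$. Hence $\|u(t)\|_*\to0$ if and only if
$$
\lambda_n^{\frac12}u(t_n,\lambda_n\cdot+x_n)\weakto0\ \text{ in }L^2\qquad\text{for all }t_n\to\infty,\ \lambda_n>0,\ x_n\in\R .
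$$
In that case we say that $u$ \emph{disperses}.

\begin{thm}[Absence of dispersion]\label{thm1}
There is a universal constant $\delta\in(0,\frac1{100}]$ such that every nonzero localized solution of \eqref{HW}, of any mass, satisfies
\begin{equation}\label{alt}
\liminf_{t\to+\infty}\|u(t)\|_{4}>0\qquad\text{or}\qquad\limsup_{t\to+\infty}\|u(t)\|_*\geq\delta .
\end{equation}
In particular, no nonzero localized solution disperses.
\end{thm}

For small mass the second alternative is impossible, and we obtain a coherent wave at a fixed scale. A \emph{compact solution} is a nonzero solution $U$ on $\R$, bounded in $H^{1/2}$, for which there is a function $y(t)$ such that $\{U(t,\cdot+y(t)):t\in\R\}$ is precompact in $L^2$. Traveling waves are compact solutions.

\begin{thm}[Soliton formation for all small localized data]\label{thm2}
Let $u_0\in H^{1/2}(\R)$ be localized, with $0<M(u_0)<4\pi\delta^2$, and let $u$ be the corresponding global solution.
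\begin{itemize}
\item[(i)] There are $c>0$ and a function $x(t)$ such that
$$
\|u(t)\|_4\geq c\quad\text{and}\quad\int_{|x-x(t)|\leq1}|u(t,x)|^2\,dx\geq c\qquad\text{for all }t\in\R .
$$
\item[(ii)] There are times $t_n\to+\infty$, a nonempty finite or countable family $(U_j)$ of compact solutions, and points $x_{j,n}$ with $|x_{j,n}-x_{k,n}|\to\infty$ for $j\neq k$, such that $\sum_jM(U_j)\leq M(u_0)$ and
\begin{equation}\label{res}
\lim_{K\to\infty}\limsup_{n\to\infty}\Big\|u(t_n+t)-\sum_{j\leq K}U_j(t,\cdot-x_{j,n})\Big\|_{4}=0\qquad\text{for every }t\in\R.
\end{equation}
\item[(iii)] Each $U_j$ is strictly slower than light: its center $y_j$ satisfies
$$
\limsup_{\tau\to\infty}\ \sup_{t\in\R}\frac{|y_j(t+\tau)-y_j(t)|}{\tau}<1 .
$$
\end{itemize}
\end{thm}

Theorem \ref{thm1} also applies at the threshold mass.

\begin{cor}[The past of the minimal elements]\label{cor}
Let $u_c$ be one of the minimal mass solutions of \cite[Theorem 8.1]{KLR}, which blow up at $t=0$, with arbitrary energy $E_0>0$ and momentum $P_0\in\R$. Then either $u_c$ also blows up at a finite negative time, or it exists on $(-\infty,0)$ and satisfies \eqref{alt} as $t\to-\infty$. In the second case it neither disperses nor scatters in $H^{1/2}$.
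\end{cor}

{\it Comments on the results.}

\medskip
{\it 1. From special solutions to all solutions}: The traveling waves of \cite{KLR} show that some small solutions do not decay. Theorem \ref{thm2} shows that, among small localized solutions, only $u=0$ decays. If $2E<|P|$, this is immediate from the conservation laws, since $\frac12\|u(t)\|_4^4\geq|P|-2E$. That condition fails for all small real or even data, which have $P=0<E$. For such data the binding energy appears only after the left and right moving waves have separated. We know of no earlier result of this kind for \eqref{HW}.

\medskip
{\it 2. Role of the localization}: Mass spread over a length $T$ has potential energy at least of order $M^2/T$. Condition \eqref{loc} says that the energy arriving from distances larger than $T$ is negligible in comparison. We do not know whether the theorems hold for all data in $H^{1/2}$.

\medskip
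{\it 3. The method}: Monotonicity of localized conserved quantities goes back to Martel and Merle \cite{MM}, and was adapted to nonlocal dispersion by Kenig and Martel \cite{KM}. A localized energy is also central in \cite{GLPR}. In those works the solution is close to given solitons, whereas Proposition \ref{prop:mono} needs no reference solution. The difficulty here is that the errors caused by the nonlocality of $D$ scale exactly like the nonlinear gain.

\medskip
{\it 4. Weak soliton resolution}: The decomposition \eqref{res} follows from a soft argument in the spirit of Tao \cite{Ta} and of Duyckaerts, Kenig and Merle \cite{DKM}. Such an argument cannot tell whether any profile is present. The essential point of (ii) is that the family is never empty.

\medskip
Our results stop short of full soliton resolution in two ways. First, we do not prove that the $U_j$ are traveling waves. This would require a rigidity theorem excluding breathers, which do exist for the Szeg\H o equation. Second, for large mass we do not exclude that the bubbles in the second alternative of \eqref{alt} live at scales tending to infinity. We expect the first alternative to hold whenever $0<M<M(Q)$.

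\medskip
{\bf Notation and Definitions}. We write $(f,g)=\int\bar fg$, $\|\cdot\|_p=\|\cdot\|_{L^p(\R)}$, $\hat g(\xi)=\int e^{-ix\xi}g\,dx$ and $D_-=D\Pi_-$. Thus $D+i\partial_x=2D_-$. The constants in $\lesssim$ and the constants $C$ depend only on cutoff functions fixed once and for all. Those in $\lesssim_u$ may also depend on the solution. For $g\in H^{1/2}$ and $R>0$ we set
$$
G[g](x)=\Big(2\int_0^\infty|De^{-sD}g_-(x)|^2\,ds\Big)^{\frac12},\qquad \mu_R(g)=\frac1{2\pi}\int\frac{|\hat g(\xi)|^2}{1+R|\xi|}\,d\xi .
$$
By Plancherel's theorem, $\int G[g]^2=\|D^{1/2}g_-\|_2^2$. So $G^2$ is a nonnegative density for the kinetic energy of the left moving waves. The quantity $\mu_R(g)\leq M(g)$ decreases with $R$ and measures the mass at frequencies $|\xi|\lesssim1/R$.

\section{Sketch of the Proof of Theorem \ref{thm1}}

The Hamiltonian in the frame $x-t$ is
$$
2E-P=2\|D^{\frac12}u_-\|_2^2-\frac12\|u\|_4^4 .
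$$
Right moving waves enter it only through their potential energy, which is negative. Up to low frequency errors, its density $h=2G^2-\frac12|u|^4$ satisfies
$$
\partial_th=\partial_x\Big(2G^2+\frac12|u|^4-2\Re\big(|u|^2\bar u\,u_-\big)\Big).
$$
If $\|u\|_*$ is small, the expression in parentheses is bounded below by a multiple of $|u|^4$. So $h$ always flows to the left.

Place a cut of width $T$ at distance about $T$ to the right of the data. By \eqref{loc}, the amount of $h$ beyond the cut is initially $o(1/T)$. Each wave that crosses the cut lowers this amount, and the total decrease is at least of order $M^2/T$ for this cut or its mirror image. If this decrease beats the errors, the amount becomes negative and stays away from zero, which forces $\|u(t)\|_4$ to stay away from zero.

The errors have size $\mu/T$, where $\mu$ is the mass at frequencies $|\xi|\lesssim1/t$ at large times $t$. The trivial bound $\mu\leq M$ is useless when $M$ is small. However, these frequencies are fed only by the nonlinearity. Duhamel's formula therefore bounds $\mu$ by a small multiple of the same space-time integral of $|u|^4$ that drives the decrease.

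Section \ref{sec:mono} contains the monotonicity formula, and Section \ref{sec:proof} carries out this argument. The compact solutions are extracted in Section \ref{sec:compact}.

\section{The Monotonicity Formula}\label{sec:mono}

We begin with a pointwise Gagliardo--Nirenberg inequality. The proof uses Hedberg's splitting argument \cite{He}.

\begin{lemma}\label{lem:point}
For $g\in H^{1/2}$ we have
\begin{equation}\label{point}
|g_-|^4\leq8\|g\|_*^2\,G[g]^2\quad\text{a.e.},\qquad\qquad\|g\|_4^4\leq64\|g\|_*^2\|D^{\frac12}g\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
For almost every $x$ and all $r>0$, we have $g_-=e^{-rD}g_-+\int_0^rDe^{-sD}g_-\,ds$. Therefore
$$
|g_-|\leq r^{-\frac12}\|g\|_*+(r/2)^{\frac12}G[g].
$$
Minimizing in $r$ gives the first bound. Integrating it gives $\|g_-\|_4^4\leq8\|g\|_*^2\|D^{1/2}g_-\|_2^2$. The same holds for $g_+$ by reflection, and $|g|^4\leq8(|g_+|^4+|g_-|^4)$.
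\end{proof}

Fix a smooth function $\Phi$ with $\Phi=0$ on $(-\infty,0]$, $\Phi=1$ on $[1,\infty)$ and $\Phi'>0$ on $(0,1)$. For $T>0$ and $t\geq0$, let
$$
R=t+4T,\qquad x_0=\frac T4-\frac t2,\qquad s=\frac{x-x_0}{R},\qquad\varphi(t,x)=\Phi(s).
$$
Then
\begin{equation}\label{speed}
\varphi_t=-\theta\varphi_x,\qquad\text{where }\theta=s-\tfrac12\in[-\tfrac12,\tfrac12]\ \text{ on the support of }\varphi_x .
\end{equation}
We also note that $R+|x-x_0|\geq\frac12(T+t+|x|)$. Define the localized energy
\begin{equation}\label{defH}
\cH_T(t)=2\|D^{\frac12}(\varphi u)_-\|_2^2-\frac12\int\varphi^2|u|^4\ \geq\ -\frac12\|u(t)\|_4^4
\end{equation}
and the error term
$$
\cE_T(t)=\frac{\mu_R(u(t))}{R^2}+\mu_R(u(t))^{\frac12}\int\frac{\varphi\,|u|^3}{(T+t+|x|)^{3/2}}\,dx .
$$

\begin{prop}[Monotonicity formula]\label{prop:mono}
Let $u$ solve \eqref{HW} on $[t_1,t_2]\subset[0,\infty)$, and put $G=G[u(t)]$. Then
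\begin{multline}\label{mono}
\cH_T(t_2)+\int_{t_1}^{t_2}\!\!\int\varphi\varphi_x\Big(2G^2+\frac14|u|^4-1728\,|u_-|^4\Big)dx\,dt\\
\leq\cH_T(t_1)+C\int_{t_1}^{t_2}\cE_T(t)\,dt .
\end{multline}
\end{prop}

\begin{proof}
Every term is continuous with respect to $u\in C([t_1,t_2];H^{1/2})$. By Appendix \ref{app:cauchy}, we may therefore assume that $u$ takes values in $H^2$.

\medskip
{\bf Step 1: An exact identity.}
Let a dot denote $\partial_t+\partial_x$, and put $f=|u|^2u$ and $z=2D_-u-f$. The equation reads $\dot u=-iz$. Since $D_-$ commutes with translations,
$$
\frac{d\cH_T}{dt}=4\Re\big(\dot\varphi u,D_-(\varphi u)\big)-\int\varphi\dot\varphi|u|^4+2\Re\big(\varphi\dot u,\,2D_-(\varphi u)-\varphi f\big).
$$
In the last term we write $2D_-(\varphi u)-\varphi f=\varphi z+2[D_-,\varphi]u$, and we note that $\Re(-i\varphi z,\varphi z)=0$. Lemma \ref{lem:comm} gives $[D_-,\varphi]=i\varphi_x\Pi_-+S$. So the last term equals
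$$
-4\Re(z,\varphi\varphi_xu_-)+4\Re(-i\varphi z,Su).
$$
Consequently,
\begin{align*}
\frac{d\cH_T}{dt}={}&4\Re\big(\dot\varphi u,D_-(\varphi u)\big)-8\Re(\varphi\varphi_xu_-,Du_-)\\
&-\int\varphi\dot\varphi|u|^4+4\Re\int\varphi\varphi_x\bar fu_-+4\Re(-i\varphi z,Su).
\end{align*}

{\bf Step 2: Sign of the flux.}
By \eqref{speed}, we have $\dot\varphi=(1-\theta)\varphi_x$. Both $R\dot\varphi$ and $R\varphi\varphi_x$ are fixed compactly supported functions of $s$. We apply \eqref{quad} to the first two terms and \eqref{Sbounds} to the last one, and find
$$
\frac{d\cH_T}{dt}=-\int\varphi\varphi_x\Big(4(1+\theta)G^2+(1-\theta)|u|^4-4\Re(\bar fu_-)\Big)+O(\cE_T).
$$
Now use $|\theta|\leq\frac12$, $\varphi\varphi_x\geq0$, and the inequality $4a^3b\leq\frac14a^4+1728\,b^4$ for $a,b\geq0$. Integration in time gives \eqref{mono}.
\end{proof}

\section{Absence of Dispersion}\label{sec:proof}

\subsection{Preliminaries}

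The mass travels at bounded speed. Indeed, let $b$ be smooth and real with $b'$ compactly supported, and put $b_R=b((\cdot-x_0)/R)$, where $x_0$ and $R$ do not depend on time. The function $g=b_Ru$ solves
\begin{equation}\label{trunc}
i\partial_tg=Dg-|u|^2g-[D,b_R]u .
\end{equation}
By Lemma \ref{lem:comm}, $\|[D,b_R]u\|_2\lesssim M^{1/2}/R$. Hence
\begin{equation}\label{finite}
\|b_Ru(t)\|_2\leq\|b_Ru(t')\|_2+CM^{\frac12}|t-t'|/R .
\end{equation}
In particular, every forward global solution satisfies
\begin{equation}\label{tight}
\limsup_{t\to\infty}\|\chi_{Lt}\,u(t)\|_2\lesssim M^{\frac12}/L\qquad\text{for every }L>0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}

Let $\delta\leq\frac1{100}$, to be fixed at the end. Suppose that $u\neq0$ is a localized solution for which \eqref{alt} fails. Then there is $t_0\geq1$ such that
\begin{equation}\label{contra}
\sup_{t\geq t_0}\|u(t)\|_*\leq\delta,\qquad\qquad\liminf_{t\to\infty}\|u(t)\|_4=0 .
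\end{equation}
By \eqref{point} and energy conservation, $u$ is bounded in $H^{1/2}$ on $[t_0,\infty)$. For $j\geq0$, define
$$
\Omega_j=\{(t,x):t\geq t_0,\ 2^j\leq t+|x|<2^{j+1}\},\qquad\Lambda_j=\iint_{\Omega_j}|u|^4\,dx\,dt\ \lesssim_u2^j .
$$
We will compare the two scale invariant quantities
$$
\Lambda=\limsup_{j\to\infty}\Lambda_j\in[0,\infty],\qquad\qquad\mu=\limsup_{t\to\infty}\mu_t(u(t))\in[0,M].
$$

{\bf Step 1: Lower bound on the potential energy.}
We claim that
\begin{equation}\label{lower}
\Lambda\gtrsim M^2 .
\end{equation}
By \eqref{tight}, there is a universal $L$ such that $\int_{|x|\leq2Lt}|u(t)|^2\geq M/2$ for large $t$. The Cauchy--Schwarz inequality then gives $\int_{|x|\leq2Lt}|u(t)|^4\gtrsim M^2/t$. Integrate over $2^n\leq t\leq2^{n+1}$. The domain of integration is covered by a bounded number of the sets $\Omega_j$ with $j\geq n$, and \eqref{lower} follows.

\medskip
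{\bf Step 2: The initial time interval.}
We claim that
\begin{equation}\label{initial}
\limsup_{T\to\infty}\ T\,\cH_T(t_0)\leq0 .
\end{equation}
Write $u=u^1+u^2$ with $u^1=\chi_{R_0}u$. By assumption, $u^1$ extends to an element of $C([0,t_0];H^{1/2})$, and $g=u^1(0)$ is localized. The function $u^2$ is supported in $|x|\leq2R_0$, and $\|u^2\|_1\lesssim_u1$. For $T$ large and $t\leq t_0$, the weight $\varphi$ is supported in $x\geq T/8$, where $u=u^1$.

We have $\varphi(0)g=\varphi(0)\chi_{T/8}\,g$. Multiplication by $\Phi$ is bounded on $H^{1/2}$, so rescaling and \eqref{loc} give
$$
\limsup_{t\to0^+}\cH_T(t)\leq2\|D^{\frac12}(\varphi(0)g)\|_2^2\lesssim\|D^{\frac12}(\chi_{T/8}\,g)\|_2^2+\frac1T\|\chi_{T/8}\,g\|_2^2=o\Big(\frac1T\Big).
$$
The functions $u^1_-(t)$, $0\leq t\leq t_0$, form a compact subset of $L^4$. Moreover, $|u^2_-(t,x)|\lesssim_u1/|x|$ for $|x|\geq4R_0$. Thus, uniformly for $0<t\leq t_0$,
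$$
\int\varphi\varphi_x|u_-|^4\lesssim\frac1T\int_{x\geq T/8}|u_-|^4=o\Big(\frac1T\Big),\qquad\quad\cE_T(t)\lesssim_uT^{-\frac32}.
$$
Apply \eqref{mono} on $[t_1,t_0]$ and let $t_1\to0^+$. This proves \eqref{initial}.

\medskip
{\bf Step 3: Upper bound on the potential energy.}
We claim that
\begin{equation}\label{upper}
\Lambda\lesssim(1+M)\,\mu .
\end{equation}
For $t\geq t_0$, \eqref{point} and \eqref{contra} give $1728|u_-|^4\leq1728\cdot8\cdot10^{-4}\,G^2\leq2G^2$. Apply \eqref{mono} on $[t_0,t_2]$, and let $t_2\to\infty$ along a sequence with $\|u(t_2)\|_4\to0$. By \eqref{defH} and \eqref{initial},
\begin{equation}\label{spacetime}
\frac14\int_{t_0}^\infty\!\!\int\varphi\varphi_x|u|^4\leq o\Big(\frac1T\Big)+C\int_{t_0}^\infty\cE_T(t)\,dt\qquad\text{as }T\to\infty .
\end{equation}

Take $T=2^n$. On $\Omega_n\cap\{x\geq0\}$ we have $\frac T2\leq x+\frac t2\leq2T$ and $4T\leq R\leq6T$. On that set, therefore, $s\in[\frac1{24},\frac7{16}]$ and $\varphi\varphi_x\gtrsim1/T$.

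To bound the errors, put $m_n=\sup_{t\geq t_0}\mu_{t+4T}(u(t))$. We have $\mu_{t+4T}\leq\mu_t$, and $\mu_{4T}(u(t))\to0$ as $T\to\infty$ uniformly on compact time intervals. Hence $\limsup_nm_n\leq\mu$. On the support of $\varphi$ we have $t+|x|\geq2^{n-2}$. The Cauchy--Schwarz inequality gives $\iint_{\Omega_j}|u|^3\leq(2^{j+1}M\Lambda_j)^{1/2}$. Thus
$$
T\int_{t_0}^\infty\cE_T(t)\,dt\lesssim m_n+(Mm_n)^{\frac12}\sum_{k\geq-2}2^{-k}\Lambda_{n+k}^{\frac12}.
$$
Insert this into \eqref{spacetime}, and add the same inequality for $u(t,-x)$. We obtain
\begin{equation}\label{rec}
\Lambda_n\lesssim o(1)+m_n+(Mm_n)^{\frac12}\sum_{k\geq-2}2^{-k}\Lambda_{n+k}^{\frac12}\qquad\text{as }n\to\infty .
\end{equation}

We absorb the sum by the usual envelope argument. Let $w(k)=\min(2^{-3k/2},2^k)$, so that $w(k)w(l)\leq w(k+l)$ for all $k,l\in\mathbb Z$. Put
$$
\tilde\Lambda_n=\sup_{j\geq0}w(j-n)\Lambda_j .
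$$
This is finite because $\Lambda_j\lesssim_u2^j$, and it satisfies $w(j-n)\tilde\Lambda_j\leq\tilde\Lambda_n$. Since $\sum_{k\geq-2}2^{-k}w(k)^{-1/2}<\infty$, the sum in \eqref{rec} is $\lesssim\tilde\Lambda_n^{1/2}$. By Young's inequality, there is a bounded sequence $\beta_j\geq0$ such that
$$
\Lambda_j\leq\beta_j+\tfrac12\tilde\Lambda_j\quad\text{for all }j\geq0,\qquad\quad\limsup_j\beta_j\lesssim(1+M)\mu .
$$
Multiply by $w(j-n)$ and take the supremum over $j$. This gives
$$
\Lambda_n\leq\tilde\Lambda_n\leq2\sup_jw(j-n)\beta_j .
$$
Since $w\leq1$ and $w(k)\to0$ as $k\to-\infty$, we get $\Lambda\leq2\limsup_j\beta_j$. This is \eqref{upper}. In particular, $0<\Lambda<\infty$.

\medskip
{\bf Step 4: The mass is small.}
We use the representation
\begin{equation}\label{poisson}
\mu_t(g)=\int_0^\infty e^{-\tau}(g,e^{-\tau tD}g)\,d\tau=\int_0^\infty e^{-\tau}\|e^{-\frac12\tau tD}g\|_2^2\,d\tau .
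\end{equation}
For $t\geq t_0$, \eqref{contra} gives $\|e^{-\tau tD}u(t)\|_\infty\leq2\delta(\tau t)^{-1/2}$. Splitting $u=\chi_{Lt}u+(1-\chi_{Lt})u$, we find
$$
(u,e^{-\tau tD}u)\leq M^{\frac12}\|\chi_{Lt}u\|_2+(4LtM)^{\frac12}\cdot2\delta(\tau t)^{-\frac12}.
$$
By \eqref{tight}, it follows that $\mu\lesssim M/L+(LM)^{1/2}\delta$. The choice $L=(M/\delta^2)^{1/3}$ gives $\mu\lesssim(M\delta)^{2/3}$. Together with \eqref{lower} and \eqref{upper}, this yields $M^{4/3}/(1+M)\lesssim\delta^{2/3}$. If $\delta$ is small enough, we conclude that
\begin{equation}\label{smallM}
M\lesssim\delta^{\frac12}\qquad\text{and}\qquad M\leq\tfrac12 .
\end{equation}

{\bf Step 5: Improved bound on the low frequencies.}
We claim that
\begin{equation}\label{improved}
\mu\lesssim M\log^3(1/M)\,\Lambda .
\end{equation}
Let $L=1/M$. Fix $\tau>0$ and a large time $t$, and put $\sigma=\tau t/2$. Apply Duhamel's formula on $[t_0,t]$ to \eqref{trunc}, with $g(t')=(1-\chi_{Lt})u(t')$. Since $\|e^{-\sigma D}\|_{L^1\to L^2}\lesssim\sigma^{-1/2}$,
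\begin{align*}
\|e^{-\sigma D}u(t)\|_2\leq{}&\|e^{-\sigma D}u(t_0)\|_2+\|\chi_{Lt}u(t_0)\|_2+\|\chi_{Lt}u(t)\|_2\\
&+\frac{CM^{\frac12}}L+\frac C{\sigma^{1/2}}\int_{t_0}^t\int_{|x|\leq2Lt}|u|^3\,dx\,dt' .
\end{align*}
The first two terms on the right tend to $0$ as $t\to\infty$, and the third is controlled by \eqref{tight}. The domain of the double integral is covered by the sets $\Omega_j$ with $2^j\leq3Lt$. We have $\Lambda_j\leq2\Lambda$ for all but finitely many $j$. So this integral is at most
$$
\sum_{2^j\leq3Lt}\big(M\min(2^{j+1},t)\,\Lambda_j\big)^{\frac12}\leq C(M\Lambda t)^{\frac12}\log(1/M)+C_u ,
$$
where $C_u$ does not depend on $t$. Therefore
$$
\limsup_{t\to\infty}\|e^{-\frac12\tau tD}u(t)\|_2^2\lesssim M^3+\tau^{-1}M\Lambda\log^2(1/M).
$$
We use this bound in \eqref{poisson} for $\tau\geq M^2$, and the trivial bound $M$ for $\tau<M^2$. The integrand is dominated by $Me^{-\tau}$, so Fatou's lemma gives
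$$
\mu\lesssim M^3+M\Lambda\log^3(1/M).
$$
Since $M^3\lesssim M\Lambda$ by \eqref{lower}, this proves \eqref{improved}.

\medskip
{\bf Step 6: Conclusion.}
By \eqref{upper}, \eqref{smallM} and \eqref{improved}, we have $\Lambda\lesssim M\log^3(1/M)\,\Lambda$, where $0<\Lambda<\infty$ and $M\lesssim\delta^{1/2}$. All the implicit constants are universal. This is a contradiction once $\delta$ is fixed small enough, and \eqref{alt} is proved.

Finally, suppose that $\|u(t)\|_*\to0$. Then \eqref{point} and energy conservation show that $u(t)$ is bounded in $H^{1/2}$ for large $t$, and then that $\|u(t)\|_4\to0$. This contradicts \eqref{alt}. \hfill$\blacksquare$

\subsection{Proof of Corollary \ref{cor}}

By \cite[Theorem 8.1 and Proposition 4.1]{KLR}, after a translation we have
$$
u_c(t,x)=\lambda^{-\frac12}e^{i\gamma}Q_{\mathcal P}\Big(\frac{x-\alpha}\lambda\Big)+\tilde u(t,x)\qquad\text{as }t\to0^- .
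$$
Here $\lambda(t)\to0$, $\alpha(t)\to0$ and $\|\tilde u(t)\|_{H^{1/2}}\to0$. The profiles satisfy, uniformly in $t$,
$$
|Q_{\mathcal P}(y)|+|yQ_{\mathcal P}'(y)|\lesssim(1+y^2)^{-1}.
$$
The first term of $u_c$ is therefore $O(\lambda^{3/2})$ in $H^1(|x|\geq1)$, and so $\chi_1u_c(t)\to0$ in $H^{1/2}$. If $u_c$ exists on $(-\infty,0)$, then $u(t)=\bar u_c(-t)$ is a localized solution, and Theorem \ref{thm1} applies.

The failure of scattering is more elementary. Suppose that $u(t)-e^{-itD}g\to0$ in $H^{1/2}$ as $t\to+\infty$. Then $u(n+t,\cdot\pm n)\weakto g_\pm(\cdot\mp t)$ as $n\to\infty$. By Lemma \ref{lem:weak}, these free waves solve \eqref{HW}, so $|g_\pm|^2g_\pm=0$. Thus $g=0$, which contradicts the conservation of mass. \hfill$\blacksquare$

\section{Formation of Compact Solutions}\label{sec:compact}

We will use the inequality
\begin{equation}\label{localGN}
\|g\|_4^4\lesssim\|g\|_{H^{1/2}}^2\ \sup_{y\in\R}\int_y^{y+1}|g|^2 .
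\end{equation}
It is obtained by summing the Gagliardo--Nirenberg inequality over unit intervals.

\subsection{Resolution along a sequence of times}

\begin{prop}\label{prop:res}
Let $u$ be a solution on $[0,\infty)$ that is bounded in $H^{1/2}$. Then there are times $t_n\to\infty$, a possibly empty family of compact solutions $U_j$ with $\sum_jM(U_j)\leq M(u)$, and pairwise diverging sequences $x_{j,n}$, such that \eqref{res} holds.
\end{prop}

\begin{proof}
{\bf Step 1: Choice of the times.}
Consider the pair correlation
$$
\Psi_R(g)=\iint_{|x-y|\leq R}|g(x)|^2|g(y)|^2\,dx\,dy .
$$
It increases to $M(g)^2$ as $R\to\infty$. For fixed $R$, it is Lipschitz on bounded subsets of $L^4$. Put
$$
\psi(R)=\liminf_{t\to\infty}\Psi_R(u(t)),\qquad\psi_\infty=\lim_{R\to\infty}\psi(R),
$$
and choose $t_n\geq n$ with $\Psi_n(u(t_n))\leq\psi_\infty+1/n$.

\medskip
{\bf Step 2: Profile decomposition.}
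We extract profiles as in \cite{Ge,HK}, passing to a diagonal subsequence. Suppose that $g^1,\dots,g^K$ have been found, and put
$$
r_n^K=u(t_n)-\sum_{j\leq K}g^j(\cdot-x_{j,n}).
$$
Let $\eta_K$ be the supremum of the $L^2$ norms of all weak limits of subsequences of translates of $r^K_n$. If $\eta_K=0$, we stop. Otherwise we choose $x_{K+1,n}$ such that $r_n^K(\cdot+x_{K+1,n})\weakto g^{K+1}$ with $\|g^{K+1}\|_2\geq\eta_K/2$. The sequences $x_{j,n}$ diverge pairwise, $u(t_n,\cdot+x_{j,n})\weakto g^j$, and $\sum_jM(g^j)\leq M(u)$. In particular, $\eta_K\to0$.

Let $U_j$ be the solution with $U_j(0)=g^j$. By Lemma \ref{lem:weak}, it is global and bounded in $H^{1/2}$, and $u(t_n+t,\cdot+x_{j,n})\weakto U_j(t)$ for every $t$. Fix $t$, and let $r_n^K(t)$ be the remainder in \eqref{res}. By asymptotic orthogonality,
$$
\limsup_n\|r_n^K(t)\|_{H^{1/2}}\leq\sup_{t'\geq0}\|u(t')\|_{H^{1/2}}.
$$

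Consider a weak limit of $r_n^K(t,\cdot+y_n)$ along a subsequence. If $y_n-x_{j,n}$ has a bounded subsequence for some $j\leq K$, this limit is zero. Otherwise, by Lemma \ref{lem:weak}, it equals $V(t)$, where $V$ is a solution and $V(0)$ is a weak limit of translates of $r_n^K$. By mass conservation, its $L^2$ norm is at most $\eta_K$. Rellich's theorem and \eqref{localGN} now give \eqref{res}.

\medskip
{\bf Step 3: Compactness of the profiles.}
By \eqref{res} and the divergence of the centers,
$$
\lim_{n\to\infty}\Psi_R(u(t_n+t))=\sum_j\Psi_R(U_j(t))\qquad\text{for all }t\in\R,\ R>0.
$$
The left side is at least $\psi(R)$. For $t=0$ it is at most $\psi_\infty$, by the choice of $t_n$. Letting $R\to\infty$ at $t=0$ gives $\sum_jM(U_j)^2\leq\psi_\infty$. Hence, for every $j$ and every $t$,
$$
\iint_{|x-y|>R}|U_j(t,x)|^2|U_j(t,y)|^2\,dx\,dy\leq\psi_\infty-\psi(R)=:\varepsilon(R),
$$
and $\varepsilon(R)\to0$ as $R\to\infty$.

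Fix $j$ and let $m=M(U_j)$. For each $t$ and $R$, there is a point $y_R(t)$ such that
$$
\int_{|x-y_R(t)|>R}|U_j(t)|^2\leq\varepsilon(R)/m .
$$
Choose $R_1$ with $\varepsilon(R_1)<m^2/2$, and put $y_j=y_{R_1}$. Two intervals that each carry more than half of the mass must meet. So $|y_R(t)-y_j(t)|\leq2R$ for $R\geq R_1$. The family $U_j(t,\cdot+y_j(t))$ is thus tight in $L^2$. Being bounded in $H^{1/2}$, it is precompact in $L^2$.
\end{proof}

\subsection{The speed of compact solutions}

\begin{lemma}\label{lem:speed}
Every compact solution $U$, with center $y(t)$, satisfies
$$\limsup_{\tau\to\infty}\ \sup_{t\in\R}\frac{|y(t+\tau)-y(t)|}\tau<1 .$$
\end{lemma}

\begin{proof}
{\bf Step 1: Both signs of the frequency are present.}
We claim that there are $c,\tau_0>0$ such that
\begin{equation}\label{both}
\int_t^{t+\tau_0}\|U_\pm(t')\|_2^2\,dt'\geq c\qquad\text{for all }t\in\R .
\end{equation}
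By reflection, it suffices to treat $U_-$. If the claim fails, there are times $t_n$ with $\int_{t_n-n}^{t_n+n}\|U_-\|_2^2\to0$. Along a subsequence, $U(t_n+t,\cdot+y(t_n))$ converges weakly to a solution $V(t)$, by Lemma \ref{lem:weak}. We have $g:=V(0)\neq0$ by compactness, and $V_-\equiv0$ by Fatou's lemma. The equation reduces to $(\partial_t+\partial_x)V=i|V|^2V$, so that
$$
V(t,\cdot+t)=e^{it|g|^2}g .
$$
Let $h\in L^2$ with $h_+=0$. Then $\int e^{it|g|^2}g\bar h=0$ for all $t\in\R$. So the image of the measure $g\bar h\,dx$ under the map $|g|^2$ is zero. It follows that $g\mathbf 1_{\{|g|>\kappa\}}$ belongs to the Hardy space $\Pi_+L^2$ for every $\kappa>0$. This function vanishes on a set of positive measure, so it is zero by the theorem of F.~and M.~Riesz. Thus $g=0$, a contradiction.

\medskip
{\bf Step 2: Motion of the center.}
Let $M=M(U)$. By tightness and \eqref{finite}, there is $A$ such that $|y(t')-y(t)|\leq A\tau$ whenever $\tau\geq1$ and $t\leq t'\leq t+\tau$. Choose $b\in C_c^\infty(\R)$ real, with $b(x)=x$ for $|x|\leq2A$. Put
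$$
\beta(x)=\tau\,b\Big(\frac{x-y(t)}\tau\Big),\qquad X(t')=\int\beta\,|U(t')|^2 .
$$
The estimates below hold as $\tau\to\infty$, uniformly in $t$ and in $t'\in[t,t+\tau]$. Compactness gives
$$
X(t')=M\big(y(t')-y(t)\big)+o(\tau),\qquad\|(1-\beta')U(t')\|_2+\mu_\tau(U(t'))=o(1).
$$
By Lemma \ref{lem:comm},
\begin{align*}
\frac{dX}{dt'}=(U,i[D,\beta]U)&=\big(U,\beta'(U_+-U_-)\big)+O(\mu_\tau(U))\\
&=\|U_+\|_2^2-\|U_-\|_2^2+o(1).
\end{align*}
Integrating, and using \eqref{both} together with $\|U_+\|_2^2+\|U_-\|_2^2=M$, we obtain
$$
M|y(t+\tau)-y(t)|\leq(M-2c/\tau_0)\,\tau+o(\tau).\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

By \eqref{star} and mass conservation, $\sup_t\|u(t)\|_*<\delta$. By \eqref{point} and energy conservation, $u$ is global and bounded in $H^{1/2}$. Apply Theorem \ref{thm1} to $u(t)$ and to $\bar u(-t)$. The second alternative in \eqref{alt} is excluded, so $\liminf_{t\to\pm\infty}\|u(t)\|_4>0$. Since $\|u(t)\|_4$ is continuous and never vanishes, it is bounded below on $\R$. With \eqref{localGN}, this proves (i).

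Proposition \ref{prop:res} gives the decomposition in (ii). If the family were empty, \eqref{res} would give $\|u(t_n)\|_4\to0$, contrary to (i). Finally, (iii) is Lemma \ref{lem:speed}. \hfill$\blacksquare$

\appendix

\section{Commutator Estimates}

For $R>0$, $x_0\in\R$ and a function $a$, we write $a_R=a((\cdot-x_0)/R)$.

\begin{lemma}\label{lem:comm}
Let $a$ and $b$ be smooth real functions, with $a$ and $b'$ compactly supported. Define $S$ by $[D_-,b_R]=ib_R'\Pi_-+S$. Then
\begin{equation}\label{Dcomm}
[D,b_R]=-ib_R'(\Pi_+-\Pi_-)+2S .
\end{equation}
For $g\in H^{1/2}$, with $\mu_R=\mu_R(g)$ and $G=G[g]$, we have
\begin{equation}\label{Sbounds}
\begin{gathered}
\|Sg\|_2\lesssim\frac{\|g\|_2}R,\qquad|(g,Sg)|\lesssim\frac{\mu_R}R,\qquad|(b_RD_-g,Sg)|\lesssim\frac{\mu_R}{R^2},\\
|Sg(x)|\lesssim\mu_R^{\frac12}\,(R+|x-x_0|)^{-\frac32},
\end{gathered}
\end{equation}
and
\begin{equation}\label{quad}
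\begin{aligned}
\Re(a_Rg_-,Dg_-)&=\int a_RG^2+O(\mu_R/R),\\
\Re\big(a_Rg,D_-(b_Rg)\big)&=\int a_Rb_RG^2+O(\mu_R/R).
\end{aligned}
\end{equation}
The constants depend only on $a$ and $b$.
\end{lemma}

\begin{proof}
Identity \eqref{Dcomm} follows from $D=2D_--i\partial_x$. For the estimates, we may take $R=1$ and $x_0=0$ by scaling and translation. Then $\mu_1$ is comparable to $\|g\|_{H^{-1/2}}^2$.

\medskip
{\bf Step 1: The operator $S$ in Fourier space.}
Let $\xi_-=\max(-\xi,0)$. We have
$$
\xi_--\eta_-+(\xi-\eta)\mathbf 1_{\eta<0}=|\xi|\,\mathbf 1_{\xi\eta<0},
$$
and therefore
$$
\widehat{Sg}(\xi)=\frac1{2\pi i}\int_{\xi\eta<0}\frac{|\xi|}{\xi-\eta}\,\widehat{b'}(\xi-\eta)\,\hat g(\eta)\,d\eta .
$$
When $\xi\eta<0$, we have $|\xi-\eta|=|\xi|+|\eta|$. So this kernel is bounded and decays rapidly in $(\xi,\eta)$. Thus $S$ maps $H^{-1/2}$ boundedly into $H^2$. This gives the first two bounds in \eqref{Sbounds}. The third follows from
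$$
|(bD_-g,Sg)|\lesssim\|g\|_{H^{-1/2}}\|bSg\|_{H^{3/2}}.
$$

{\bf Step 2: The operator $S$ in physical space.}
The operators $[D,b]$ and $\Pi_+-\Pi_-$ have the principal value kernels $\frac{b(x)-b(y)}{\pi(x-y)^2}$ and $\frac i{\pi(x-y)}$. By \eqref{Dcomm}, $S$ has the smooth kernel
$$
K(x,y)=\frac{b(x)-b(y)-b'(x)(x-y)}{2\pi(x-y)^2}.
$$
Let $b'$ be supported in $[-A,A]$, with $A\geq1$. If $|x|\leq2A$, then $|K|+|\partial_yK|\lesssim(1+|y|)^{-1}$. If $x>2A$, then $K(x,y)=0$ for $y\geq A$, while $|K|+|\partial_yK|\lesssim(|x|+|y|)^{-2}$ for $y\leq A$. The case $x<-2A$ is symmetric. Hence $\|K(x,\cdot)\|_{H^1}\lesssim(1+|x|)^{-3/2}$, which gives the last bound in \eqref{Sbounds}.

\medskip
{\bf Step 3: The quadratic forms.}
The difference $\Re(ag_-,Dg_-)-\int aG^2$ equals
$$
\frac1{(2\pi)^2}\iint_{\xi,\eta<0}\overline{\hat g(\xi)}\,\hat g(\eta)\,\hat a(\xi-\eta)\Big(\frac{|\xi|+|\eta|}2-\frac{2|\xi||\eta|}{|\xi|+|\eta|}\Big)d\xi\,d\eta .
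$$
The expression in parentheses is $\frac{(\xi-\eta)^2}{2(|\xi|+|\eta|)}$. Its product with $|\hat a(\xi-\eta)|$ is bounded by a multiple of
$$
(1+|\xi-\eta|)^{-2}(1+|\xi|)^{-\frac12}(1+|\eta|)^{-\frac12}.
$$
Young's inequality gives the first line of \eqref{quad}.

For the second line, write
$$
\Re\big(ag,D_-(bg)\big)=\Re(abg,Dg_-)+\Re(ab'g,ig_-)+\Re(g,aSg).
$$
The last term is $O(\mu_1)$ by Step 1. For $c\in C_c^\infty$, the pairings $(cg_+,g_-)$ and $(cg_+,Dg_-)$ involve only the region $\xi\eta<0$, so they are also $O(\mu_1)$. Finally, $\Re(ab'g_-,ig_-)=0$. What remains is $\Re(abg_-,Dg_-)$, and the first line of \eqref{quad} applies to it.
\end{proof}

\section{The Cauchy Problem}\label{app:cauchy}

We use the following facts from \cite[Appendix D]{KLR}. For every $u_0\in H^{1/2}$ there is a unique maximal solution $u\in C(I;H^{1/2})$ of \eqref{HW}. It conserves $M$, $P$ and $E$, and it depends continuously on $u_0$ in $H^{1/2}$. It can be continued for as long as its $H^{1/2}$ norm stays bounded, and higher Sobolev regularity persists on all of $I$. Uniqueness also holds among weakly continuous $H^{1/2}$ valued solutions. In particular, on a compact time interval, every solution is a limit in $C_tH^{1/2}$ of $H^2$ solutions.

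\begin{lemma}[Weak continuity of the flow]\label{lem:weak}
Let $u_n$ be solutions on intervals $I_n$ that exhaust $\R$, with $\sup_n\|u_n\|_{L^\infty(I_n;H^{1/2})}<\infty$. Suppose that $u_n(t_*)\weakto g$ for some $t_*$. Then the solution $U$ with $U(t_*)=g$ is global and bounded in $H^{1/2}$, and $u_n(t)\weakto U(t)$ for every $t\in\R$.
\end{lemma}

\begin{proof}
By the equation, $\partial_tu_n$ is bounded in $H^{-1/2}$. By the theorems of Arzel\`a--Ascoli and Rellich, every subsequence has a further subsequence that converges in $L^3_{\rm loc}(\R)$, locally uniformly in time. The limit is a weakly continuous solution, bounded in $H^{1/2}$, and equal to $g$ at time $t_*$. By uniqueness it is $U$.
\end{proof}

\end{document}
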